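\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\L{\mathcal{L}}
\def\H{\mathcal{H}}
\def\G{\mathcal{G}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\BV{\mathrm{BV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{The prime orbit theorem with power saving for the Lorenz attractor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Lambda$ be the classical Lorenz attractor, or a locally eventually onto geometric Lorenz attractor with a $C^{1+\beta}$ stable foliation, and let $h$ be its topological entropy. We show that $\Lambda$ contains $\Li(e^{hT})+O(e^{(h-\delta)T})$ periodic orbits of period at most $T$, for some $\delta>0$. The proof rests on a Dolgopyat inequality in bounded variation for the non-Markov Lorenz map, with the weights of the measure of maximal entropy. It also shows that this measure mixes exponentially.
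\end{abstract}

\section{Introduction}

Margulis \cite{M} and Parry \& Pollicott \cite{PP} showed that a weak mixing uniformly hyperbolic flow of entropy $h$ has asymptotically $e^{hT}/hT$ closed orbits of period at most $T$. The estimate on twisted transfer operators due to Dolgopyat \cite{D} allowed Pollicott \& Sharp \cite{PS} to add a power-saving error term for negatively curved surfaces.

Dolgopyat's method was carried over to countable Markov maps by Baladi \& Vall\'ee \cite{BV}, and from there to Lorenz attractors by Ara\'ujo \& Varandas \cite{AV} and Ara\'ujo \& Melbourne \cite{AM}. These papers concern the physical measure, whereas periodic orbits are governed by the measure of maximal entropy. General Gibbs measures are treated in \cite{DV}, for Markov maps. Bruin \& Terhesiu \cite{BT} proved the inequality without a Markov structure. They work with functions of bounded variation (BV) and trace discontinuities along the forward orbits of the endpoints of the branches. Their reference measure is Lebesgue measure, and their conditions on the map and the roof function fail at the Lorenz singularity.

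The periodic orbits of the Lorenz attractor have been studied topologically \cite{BW} and numerically \cite{Vi}. Recent work on flows with singularities provides equilibrium states \cite{PYY,LL}, symbolic models \cite{BCLLY} and growth estimates for periodic orbits \cite{PYYZ}. For counting in discrete time, see \cite{BK,LT}. To our knowledge, no asymptotic formula for the number of periodic orbits of the Lorenz flow has been established, with or without an error term.

Here we prove such a formula with a power-saving error (Theorem~\ref{thm:count}). We follow the idea of \cite{BT}, working in BV with the original map and locating the points where its branches break. The additional work comes from the reference measure, for which no doubling property is available (see Section~\ref{sec:new}).

\subsection{Examples}\label{sec:ex}
The main example is the attractor of
\[
\dot x=10(y-x),\qquad \dot y=28x-y-xz,\qquad \dot z=xy-\tfrac83z .
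\]
By Tucker's computer-assisted proof \cite{T}, it is a robust geometric Lorenz attractor. It expands area in the centre-unstable direction \cite{MPP}, and its quotient map is locally eventually onto (see \cite{LMP}). Its stable foliation is $C^{1+\beta}$ for some $\beta>0$ \cite{AM2}, so the cross-section can be made of stable leaves, as in \cite{AMV,AM}. These facts are hypotheses (L1)--(L4) below, and we take them from the cited papers. They also hold for nearby parameters, and for every locally eventually onto geometric Lorenz attractor with a $C^{1+\beta}$ stable foliation.

We do not treat attractors whose stable foliation is only H\"older, and we do not compute $\delta$.

\section{Setting, hypotheses and results}\label{sec:setup}

The letters $C$ and $c$ denote positive constants whose values may change from line to line.

\subsection{The flow and the cross-section.}
Let $Z_t$ be the flow of a $C^2$ vector field on $\R^d$, $d\ge3$, and let $\Lambda$ be a compact attracting set. Put $I=[-1,1]$, and let $B$ be the closed unit ball of $\R^{d-2}$. We assume the following for some $\beta\in(0,1]$ and $\lambda>0$.
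\begin{itemize}
\item[(L1)] $\Lambda$ contains exactly one equilibrium $O$. It is hyperbolic, with a one-dimensional unstable manifold.
\item[(L2)] The basin of $\Lambda$ contains a $C^{1+\beta}$ embedded cross-section $\Sigma\cong I\times B$ which meets every orbit in $\Lambda\setminus\{O\}$. The leaf $\{0\}\times B$ flows to $O$ without returning. Orbits starting near this leaf pass close to $O$ and then follow an unstable separatrix back to $\Sigma$. For $x\ne0$, the first return time of $(x,y)$ is a function $r(x)$ of $x$ alone, and the return map has the form $R(x,y)=(f(x),g(x,y))$. Finally, $\diam Z_t(\{x\}\times B)\le Ce^{-\lambda t}$ for $t\ge0$.
\end{itemize}
Thus $f$ and $r$ are $C^1$ on $[-1,0)$ and on $(0,1]$, $\inf r>0$, and $r(x)\to\infty$ as $x\to0$. We leave $f(0)$ undefined and write $r_n=\sum_{j<n}r\circ f^j$. Since leaves are contracted, the periodic orbits $\gamma\subset\Lambda$ (the equilibrium is not counted) correspond bijectively to those of $f$. If $x$ has least period $n$, the corresponding orbit has least period $\ell(\gamma)=r_n(x)$.

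\subsection{Expansion and transitivity.}
\begin{itemize}
\item[(L3)] $f$ is increasing on both branches, $f(0^-)=1$, $f(0^+)=-1$ and $f(\pm1)\in(-1,1)$. Moreover $(f^n)'\ge c\,e^{\lambda r_n}$ wherever $f^n$ is defined.
\item[(L4)] $\bigcup_{n\ge0}f^n(J)\supset(-1,1)$ for every non-empty open interval $J\subset I$.
\end{itemize}
The inequality in (L3) is the expansion of area. In the geometric model $f(1)>0$, and being locally eventually onto means that some $f^n(J)$ contains $(0,1)$. This implies (L4). We assume nothing further about the orbits of $\pm1$.

\subsection{The roof function.}
No linearization at $O$ is needed. The next lemma is all that we use about the singularity.

\begin{lemma}\label{lem:roof}
We have $|r'(x)|/f'(x)\to\infty$ as $x\to0$. There is $C_1$ such that, for $x,\tilde x$ in the same branch,
\begin{equation}\label{eq:poly}
f'(x)+|r'(x)|\le e^{C_1r(x)},\qquad |f'(x)-f'(\tilde x)|\le e^{C_1(r(x)+r(\tilde x))}|x-\tilde x|^\beta .
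\end{equation}
\end{lemma}

\begin{proof}
Use the $C^{1+\beta}$ coordinates $(x,y,t)$ near $\Sigma$, where $t$ is flow time, and let $e(x)$ be the vector $\partial_x$ at $(x,0)\in\Sigma$. Differentiating $R(x,0)=Z_{r(x)}(x,0)$ gives
\[
DZ_{r(x)}e(x)=f'(x)\,\partial_x+\partial_xg(x,0)\,\partial_y-r'(x)\,\partial_t .
\]
The curve $I\times\{0\}$ crosses the stable manifold of $O$ transversally at $x=0$. By the inclination lemma, as $x\to0$ the direction of this vector tends to that of the separatrix, which is $\partial_t$. This proves the first claim. In particular $r$ is monotone on each side near $0$, so $\max_{[x,\tilde x]}r\le r(x)+r(\tilde x)+C$.

By Gronwall's inequality, the first and second derivatives of $(t,p)\mapsto Z_t(p)$ are $O(e^{Ct})$ for $p\in\Sigma$. This bounds $f'$, $r'$ and $\partial_xg$ by $Ce^{Cr}$. As the coordinate frame is $\beta$-H\"older, it also gives the H\"older estimate. Multiplicative constants can be absorbed in $C_1$ because $\inf r>0$.
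\end{proof}

\subsection{The transfer operator.}
Let $\Var\vp$ be the total variation of an everywhere defined function $\vp:I\to\mathbb C$, extended by zero to $\R$. This is a norm on $\BV$, and $\|\vp\|_\infty\le\Var\vp$. For $s=\sigma+ib$ with $\sigma>0$, put
\[
\L_s\vp(x)=\sum_{f(y)=x}e^{-sr(y)}\vp(y).
\]
Let $h$ be the topological entropy of the flow on $\Lambda$. The following is proved in Appendix~\ref{app:LY}.

\begin{prop}\label{prop:spec}
The operators $\L_s$ are bounded on $\BV$, depend analytically on $s$, and have essential spectral radius less than $1$. Moreover $h>0$, and:
\begin{itemize}
\item[(a)] There is a non-atomic probability measure $\nu$ of full support such that $\nu(\L_h\vp)=\nu(\vp)$.
\item[(b)] The eigenvalue $1$ of $\L_h$ is algebraically simple. Its eigenfunction $\rho$, normalized by $\nu(\rho)=1$, is continuous, positive on $(-1,1)$ and zero at $\pm1$. Also $\L_h1\le C\rho$.
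\item[(c)] The measure $m=\rho\nu$ is $f$-invariant and ergodic, and $\bar r=\int r\,dm<\infty$. The corresponding flow-invariant probability $\mu$ is the unique measure of maximal entropy on $\Lambda$.
\end{itemize}
\end{prop}

\subsection{Main results}
Let $\pi(T)$ be the number of periodic orbits $\gamma\subset\Lambda$ with $\ell(\gamma)\le T$, and let $\Li(x)=\int_2^xdt/\log t$.

\begin{thm}\label{thm:count}
Assume (L1)--(L4). There is $\delta>0$ such that
\[
\pi(T)=\Li(e^{hT})+O(e^{(h-\delta)T}).
\]
Moreover, for every bounded Lipschitz function $\Phi$ on $\R^d$,
\begin{equation}\label{eq:equi}
\sum_{\ell(\gamma)\le T}\int_\gamma\Phi\,dt=\frac{e^{hT}}{h}\,\mu(\Phi)+O\big(\|\Phi\|_{\rm Lip}\,e^{(h-\delta)T}\big).
\end{equation}
\end{thm}

Take $\delta<h/2$ and $\zeta(s)=\prod_\gamma(1-e^{-s\ell(\gamma)})^{-1}$. The Laplace transform of \eqref{eq:equi} with $\Phi=1$ shows that $(s-h)\zeta(s)$ extends analytically and without zeros to $\sigma>h-\delta$.

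Theorem~\ref{thm:count} is deduced from a Dolgopyat inequality. Write $\|\cdot\|_1$ for the norm of $L^1(\nu)$ and, as in \cite{BT}, put $\|\vp\|_b=(1+|b|)^{-1}\Var\vp+\|\vp\|_1$.

\begin{thm}\label{thm:dolg}
Assume (L1)--(L4). There are $\eps_0,\gamma_0\in(0,1)$ and $A_0,b_0>0$ such that $\|\L_s^n\|_b\le\gamma_0^n$ whenever $|\sigma-h|\le\eps_0$, $|b|\ge b_0$ and $n\ge A_0\log|b|$.
\end{thm}

\subsection{Application to the measure of maximal entropy}

\begin{thm}\label{thm:mix}
Assume (L1)--(L4). For all bounded Lipschitz $\Phi,\Psi$ and all $t\ge0$,
\[
\Big|\int\Phi\cdot\Psi\circ Z_t\,d\mu-\mu(\Phi)\mu(\Psi)\Big|\le Ce^{-ct}\|\Phi\|_{\rm Lip}\|\Psi\|_{\rm Lip}.
\]
\end{thm}

This is proved in Appendix~\ref{app:mix}.

\section{Twisted operators and the normalized backward chain}\label{sec:op}

Let $\H_n$ be the set of inverse branches of $f^n$, and write $r_w=r_n\circ w$ for $w\in\H_n$. Fix $\theta\in(0,1)$ such that $w'\le C\theta^n$ and $e^{-hr_n}\le\theta^n$. A \emph{cut point} of order $n$ is a point where $f^n$ is undefined. We set $e^{-sr_n}=0$ at these points, which makes this function continuous on $I$.

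\begin{prop}[Lasota--Yorke inequalities]\label{prop:LY}
After increasing $\theta<1$, the following hold for $n\ge1$ and $\vp\in\BV$:
\begin{align}
\Var\L_h^n\vp+\sum_{w\in\H_n}\sup_{\range(w)}|e^{-hr_n}\vp|&\le C\theta^n\Var\vp+C\|\vp\|_1,\label{eq:LY1}\\
\Var\L_s^n\vp&\le\theta^n\Var\vp+C|s|\,\|\vp\|_\infty&&(\sigma=h),\label{eq:LY2}\\
\Var\L_s^n\vp&\le C|s|\,2^n\Var\vp&&(\sigma\ge h/2).\label{eq:LY3}
\end{align}
\end{prop}

The proof is in Appendix~\ref{app:LY}. In particular $\L_h^n1\le C$.

The normalized operator $\vp\mapsto\rho^{-1}\L_h(\rho\vp)$ defines a Markov chain $x=y_0,y_1,\dots$ on $(-1,1)$. It moves from $x$ to $y\in f^{-1}(x)$ with probability $e^{-hr(y)}\rho(y)/\rho(x)$. If $y_0$ has law $m$, then so has every $y_j$. Since $\L_h(e^{hr})\le2$, we have
\begin{equation}\label{eq:mom}
\E_x\,e^{hr(y_j)}\le\frac{C}{\rho(x)}\quad(j\ge1),\qquad \int e^{hr}\,d\nu\le2 .
\end{equation}

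\begin{lemma}\label{lem:LD}
Let $\G$ be a finite union of intervals and $\xi=r1_{I\setminus\G}$. If $\int\xi\,dm<\eps$, then $m\{\sum_{j<n}\xi\circ f^j\ge\eps n\}\le Ce^{-cn}$.
\end{lemma}

\begin{proof}
The operator $\mathcal M_t\vp=\L_h(e^{t\xi}\vp)=\L_h(1_\G\vp)+\L_{h-t}(1_{I\setminus\G}\vp)$ is analytic in $t$. For small $t>0$ it is positive and quasi-compact, and its spectral radius is close to $1$. By positivity the spectral radius is an eigenvalue (the argument is recalled in Appendix~\ref{app:LY}). It is therefore the perturbed simple eigenvalue $1+t\int\xi\,dm+O(t^2)$, which is less than $e^{t\eps}$. Now apply Markov's inequality to $\int\exp(t\sum_{j<n}\xi\circ f^j)\,dm=\nu(\mathcal M_t^n\rho)$.
\end{proof}

\section{Ideas of the proof}\label{sec:new}

By induction, the endpoints of $\dom(w)$, for $w\in\H_j$ and $j\le n$, lie in
\[
X_n=\{f^j(\pm1):0\le j\le n\},
\]
where undefined iterates are omitted. Keeping track of these points is the idea taken from \cite{BT}. There the jumps are built into an invariant cone. We use instead that $\#X_n=O(\log|b|)$ when $n$ is of order $\log|b|$, so that a polynomially small neighbourhood of $X_n$ can be discarded. On each remaining short interval the inverse branches form a fixed tree. The same device compares periodic points with preimages in Section~\ref{sec:count}.

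On this tree we construct majorants in the manner of Dolgopyat \cite{D}, scale by scale as in Dyatlov \& Jin \cite{DJ}. A cancellation needs two branches whose phases separate, and two pieces of $\nu$ of comparable mass. The second requirement is usually met by a doubling property. We only know that $\nu$ has positive dimension, which gives such pieces at a positive proportion of scales. We compensate by finding suitable branches at almost all scales. Non-concentration on a proportion of scales also replaces doubling in the work of Khalil \cite{K}, by a different method.

The separation of phases comes from the equilibrium, as in \cite{AV,AMV}. The weight $e^{-hr}$ vanishes at the singularity, so \eqref{eq:mom} controls the unbounded derivatives in \eqref{eq:poly}.

\section{Towards cancellation: distortion, scales and slopes}\label{sec:prep}

Increase $C_1$ so that $C_1\ge h$, and put $\alpha=h/(2C_1)$.

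\begin{lemma}\label{lem:dist}
Let $w\in\H_n$, let $J\subset\dom(w)$ be an interval, and let $x_0\in J$. Suppose that $r(f^jwx_0)\le\Theta$ for all $j<n$, and that $e^{2C_1\Theta}|J|^\beta$ is sufficiently small. Then, for $x\in J$,
\[
\sum_{j<n}|r(f^jwx)-r(f^jwx_0)|+\Big|\log\frac{w'(x)}{w'(x_0)}\Big|\le Ce^{2C_1\Theta}|J|^\beta .
\]
\end{lemma}

\begin{proof}
The interval $f^jw(J)$ has length at most $C\theta^{n-j}|J|$. By \eqref{eq:poly}, the function $e^{-C_1r}$ is $C_1$-Lipschitz, so $r\le\Theta+1$ on this interval. Apply \eqref{eq:poly} there, use $\inf f'>0$, and sum over $j$.
\end{proof}

\begin{lemma}\label{lem:frost}
For every interval $J$ we have $\nu(J)\le C|J|^\alpha$.
\end{lemma}

\begin{proof}
By \eqref{eq:poly}, $|r_n'|\le ne^{C_1r_n}$. Hence $e^{-2C_1r_n}$ is Lipschitz uniformly in $n$. We may take $J$ open. By expansion there is a least $n$ such that $J$ contains a cut point of order $n$. Then $e^{-2C_1r_n}\le C|J|$ on $J$, and $f^n$ is at most two-to-one on $J$. So $\nu(J)=\nu(\L_h^n1_J)\le C|J|^\alpha$.
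\end{proof}

Fix an integer $M$ with $M^{\alpha/2}\ge8$, and $c_1>0$ with $(Mc_1)^{\alpha/4}\le1/4$. A \emph{cell of level $k$} is a half-open $M$-adic interval in $I$ of length $M^{-k}$. A child $J'$ of a cell $J$ is \emph{heavy} if $\nu(J')\ge c_1\nu(J)$, and \emph{light} otherwise. We say that $J$ \emph{splits} if it has two non-adjacent heavy children.

\begin{lemma}\label{lem:split}
Outside a set of $\nu$-measure $C2^{-K}$, every point lies in at least $\alpha K/4$ splitting cells of level less than $K$.
\end{lemma}

\begin{proof}
At each level, the conditional probability of passing to a light child is at most $Mc_1$. So the points making at least $\alpha K/4$ such steps have measure at most $2^K(Mc_1)^{\alpha K/4}\le2^{-K}$.

A cell which does not split has at most two heavy children. Consider the cells of level $K$ reached with fewer than $\alpha K/4$ light steps and fewer than $\alpha K/4$ splitting ancestors. Choosing first the exceptional levels and then the children, we find at most $2\cdot2^K\cdot2^KM^{\alpha K/2}$ such cells. By Lemma~\ref{lem:frost}, their total measure is at most $C4^KM^{-\alpha K/2}\le C2^{-K}$.
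\end{proof}

The next lemma plays the role of the uniform non-integrability condition.

\begin{lemma}\label{lem:UNI}
For every $\eps>0$ there is $c_2\in(0,1)$ such that the following holds for all large $D$. There are a constant $C_D$ and a finite union of intervals $\G\subset(-1,1)\setminus\{0\}$ with $\int_{I\setminus\G}r\,dm<\eps$, such that every $y\in\G$ satisfies $f'(y)\le1/c_2$ and lies in the domains of two branches $a_1,a_2\in\H_D$ with
\[
\rho(a_iy)\ge c_2,\qquad r_{a_i}(y)\le C_D,\qquad c_2\le|r_{a_1}'(y)-r_{a_2}'(y)|\le1/c_2 .
\]
\end{lemma}

\begin{proof}
Along the backward chain, put $S_D=\sum_{j=1}^Dr'(y_j)/(f^j)'(y_j)$. This equals $r_a'(y_0)$, where $a\in\H_D$ is the branch followed. By \eqref{eq:poly} and \eqref{eq:mom}, the $\alpha$-th moment of the $j$-th term is at most $C\theta^{\alpha j}/\rho(y_0)$. Hence $S=\lim S_D$ exists almost surely, and
\begin{equation}\label{eq:slope}
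\E_x|S|^\alpha\le C/\rho(x).
\end{equation}

Let $E$ be the set of starting points $x$ for which $S$ is almost surely equal to a constant $\psi(x)$. We claim that $m(E)=0$. If $y\in(-1,1)$ and $f(y)\in E$, then $y\in E$ and
\begin{equation}\label{eq:cohom}
f'(y)\,\psi(fy)=r'(y)+\psi(y).
\end{equation}
By ergodicity, $m(E)$ is $0$ or $1$. In the second case $f^{-2}E$ is dense, and we let $y\to0^-$ in this set. Then $fy\to1$ and $f^2y\to f(1)\in(-1,1)$. By \eqref{eq:slope}, both $\psi(y)$ and $\psi(f^2y)$ stay bounded. Equation \eqref{eq:cohom} at $fy$ shows that $\psi(fy)$ stays bounded. The same equation at $y$ then bounds $r'(y)/f'(y)$, contrary to Lemma~\ref{lem:roof}. This proves the claim.

Choose $\eps'$ such that $r$ has integral less than $\eps$ over every set of $m$-measure at most $3\eps'$. Run two independent chains from $x$, with limits $S$ and $\tilde S$. By the claim there is $c'\in(0,\frac12)$ such that, outside a set of $x$ of measure $\eps'$, we have $f'(x)<1/c'$ and the event $2c'<|S-\tilde S|<1/(2c')$ has probability greater than $c'$.

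Take $c_2<c'$ with $m\{\rho\le c_2\}<c'\eps'/4$. Consider the event that one of the two chains has $\rho(y_D)\le c_2$ or $|S-S_D|\ge c'/2$. If $x$ has law $m$ and $D$ is large, its probability is less than $c'\eps'$. Its conditional probability is therefore less than $c'$ outside a set of $x$ of measure $\eps'$.

It follows that the inequalities involving $c_2$ hold strictly on a set of measure at least $1-2\eps'$. Off the finite set $X_D$ they are open conditions. Take for $\G$ a finite union of closed intervals in this open set with $m(\G)\ge1-3\eps'$. The constant $C_D$ exists by compactness.
\end{proof}

\section{The cancellation lemma}\label{sec:canc}

Choose $A$ with $\theta^A=e^{-3}$, and $C_2$ with $1+\log^+f'/\log M\le C_2r$. Apply Lemma~\ref{lem:UNI} with $\eps=\alpha/(13C_2A\log M)$ to obtain $c_2$, and put $c_0=c_2^3/(16M)$. The integer $D$, which determines $\G$, is fixed in \eqref{eq:D} below. A small constant $\kappa>0$ is fixed after that, and finally $|b|$ is taken large. Put
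\[
n=\lceil A\log|b|\rceil,\quad K=\lfloor\log_M|b|\rfloor,\quad k_0=\lfloor\alpha K/12\rfloor,\quad\Theta=\delta_1\log|b|,
\]
where $\delta_1>0$ is so small that $e^{2C_1\Theta}M^{-\beta k_0}\le|b|^{-\delta_1}$ for large $|b|$.

Let $J_0$ be a cell of level $k_0$ whose closure misses $X_n$, and let $x_0\in J_0$. A \emph{node of depth $j\le n$} is a branch $u\in\H_j$ defined at $x_0$, and hence on $J_0$. We write $y_u=u(x_0)$. The descendants of $u$ are the nodes $a\circ u$, and the \emph{leaves} are the nodes of depth $n$. Let $P(v|u)$ be the transition probabilities of the backward chain on this tree. A node $u$ of depth $j$ is \emph{tame} if $r(f^iy_u)\le\Theta$ for all $i<j$. For tame nodes, Lemma~\ref{lem:dist} applies on $J_0$ with right-hand side $C|b|^{-\delta_1}$.

Attach to each leaf $w$ a number $\vp_w$ with $|\vp_w|\le1$, equal to zero if $w$ is not tame. For $x\in J_0$, define
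\[
F_u(x)=\sum_wP(w|u)\,\vp_w\,e^{-ibr_w(x)} .
\]
For a cell $J\subset J_0$, put $t(u,J)=|b|\,|J|\,u'(x_0)$. The pair $(u,J)$ is \emph{active} if $u$ is tame and has depth at most $n-D$, the cell $J$ splits, and
\[
y_u\in\G,\qquad c_2^2/4\le t(u,J)\le c_2/4 .
\]
If $v$ is $l$ generations below $u$ and $J'\subset J$, then $t(v,J')\le C\theta^l\,t(u,J)|J'|/|J|$. So there is $N=N(c_2)$ with the following property.
\begin{itemize}
\item[$(*)$] Let $(u,J)$ be active, let $w$ be a leaf below $u$, and let $x\in J$. There are at most $N$ active pairs $(v,J')$ with $v$ on the path from $u$ to $w$ and $x\in J'\subset J$.
\end{itemize}
For each active pair $(v,J)$ we shall mark one heavy child of $J$. Let $Y_u(w,x)$ be the number of active pairs $(v,J)$ with $v$ on the path from $u$ to $w$ and $x$ in the marked child. Define $U_u>0$ by
\[
U_u(x)^2=\sum_wP(w|u)\,(1-\kappa)^{Y_u(w,x)} .
\]

\begin{lemma}\label{lem:canc}
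If $\kappa$ is small and $|b|$ is large, the marks can be chosen so that $|F_u|\le U_u$ on $J_0$ for every node $u$. The thresholds for $\kappa$ and $|b|$ do not depend on $J_0$, $x_0$ or $(\vp_w)$.
\end{lemma}

\begin{proof}
We use induction from the leaves, where the claim is clear. Put $q=(1-\kappa)^N$ and $V_u^2=\sum_vP(v|u)U_v^2$, the sum being over the children of $u$. By the induction hypothesis and Cauchy--Schwarz, $|F_u|\le V_u$. By $(*)$,
\begin{equation}\label{eq:UV}
qV_u^2\le U_u^2\le V_u^2,
\end{equation}
and $U_u=V_u$ outside the marked children of the active pairs $(u,J)$. So it suffices to find, for each active pair $(u,J)$, a heavy child of $J$ on which $|F_u|^2\le qV_u^2$. Fix such a pair.

\smallskip\noindent
{\bf The majorants on $J$.} For a proper descendant $v$ of $u$, put $\bar U_v=\sup_JU_v$. Pairs whose cell strictly contains $J$ contribute a constant to $Y_v(w,\cdot)$ on $J$. The other pairs contribute at most $N$, by $(*)$. Thus $\bar U_v^2\le q^{-1}U_v^2$ on $J$. Put $V=\inf_JV_u$. Iterating \eqref{eq:UV} gives
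\begin{equation}\label{eq:energy}
\sum_{z}P(z|v)\bar U_{z}^2\le q^{-l-1}\bar U_v^2,\qquad\sum_vP(v|u)\bar U_v^2\le q^{-D}V^2 .
\end{equation}
The first sum is over the nodes $l$ generations below $v$, and the second over those $D$ generations below $u$.

\smallskip\noindent
{\bf The oscillation.} Let $\tilde F_v=e^{ibr_v}F_v$. This function is constant if $v$ is a leaf, and zero if $v$ is not tame. If $v$ is not a leaf, then $\tilde F_v=\sum_zP(z|v)e^{-ibr\circ z}\tilde F_z$, summed over the children of $v$. Iteration gives
\[
\Osc_J\tilde F_v\le\sum_zP(z|v)\,\bar U_z\,\Osc_J\big(e^{-ibr\circ z}\big),
\]
where $z$ now runs over all tame proper descendants of $v$, and $\Osc_J$ is the diameter of the image of $J$. If $z$ is $l$ generations below $v$, then \eqref{eq:poly} and Lemma~\ref{lem:dist} give
\[
\Osc_J\big(e^{-ibr\circ z}\big)\le\min\{2,\,Ce^{C_1r(y_z)}t(z,J)\}\le C\theta^{\alpha l}\,t(v,J)^\alpha e^{hr(y_z)/2}.
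\]
Take $\kappa$ so small that $q\ge\theta^\alpha$. Apply Cauchy--Schwarz in each generation, using \eqref{eq:mom} and \eqref{eq:energy}, and sum over $l$. For $v$ lying $D$ generations below $u$ we have $t(v,J)\le C\theta^D$, so we obtain
\[
\Osc_J\tilde F_v\le C_3\,\theta^{\alpha D}\rho(y_v)^{-1/2}\,\bar U_v,
\]
with $C_3$ independent of $D$ and $\kappa$. We fix $D$ so large that Lemma~\ref{lem:UNI} applies and
\begin{equation}\label{eq:D}
C_3\,\theta^{\alpha D}c_2^{-1/2}\le c_0/40 .
\end{equation}
Let $a_1,a_2$ be the branches of Lemma~\ref{lem:UNI} at $y_u$, and let $v_i=a_i\circ u$. Then $\Osc_J\tilde F_{v_i}\le c_0\bar U_{v_i}/40$, and $P(v_i|u)\ge c_2e^{-hC_D}/\|\rho\|_\infty$.

\smallskip\noindent
{\bf The phases.} Take two non-adjacent heavy children of $J$, and suppose that neither can be marked. Then they contain points $x_1$ and $x_2$, respectively, with $|F_u(x_j)|^2>qV^2$. Summing over the nodes $D$ generations below $u$, we have at both points
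\[
\sum_vP(v|u)\Big(|F_v-F_u|^2+\bar U_v^2-|F_v|^2\Big)=\sum_vP(v|u)\bar U_v^2-|F_u|^2\le(q^{-D}-q)V^2 .
\]
Here $\bar U_v^2-|F_v|^2\ge0$, and the probabilities $P(v_i|u)$ are bounded below. So for small $\kappa$ and $i,j\in\{1,2\}$,
\[
|F_{v_i}(x_j)-F_u(x_j)|\le c_0V/40,\qquad\bar U_{v_i}\le2V,\qquad|F_u(x_j)|\ge V/2 .
\]
Put $\zeta_i=\exp\big(-ib(r_{v_i}(x_2)-r_{v_i}(x_1))\big)$. The oscillation bound gives $|F_{v_i}(x_2)-\zeta_iF_{v_i}(x_1)|\le c_0V/20$. Hence $|F_u(x_2)-\zeta_iF_u(x_1)|\le c_0V/10$ for both $i$, and
\begin{equation}\label{eq:zeta}
|\zeta_1-\zeta_2|\le2c_0/5 .
\end{equation}

On the other hand, $r_{v_1}-r_{v_2}=(r_{a_1}-r_{a_2})\circ u$, and $u(J_0)$ contains $y_u$ and has length tending to $0$ as $|b|\to\infty$. The function $r_D'/(f^D)'$ is uniformly continuous on the compact set $\{r_D\le C_D+1\}$. So for large $|b|$ we have $c_2/2\le|r_{a_1}'-r_{a_2}'|\le2/c_2$ on $u(J_0)$. Also $u'$ is within a factor $2$ of $u'(x_0)$ on $J_0$, and $|J|/M\le|x_1-x_2|\le|J|$. By the mean value theorem, $\zeta_1/\zeta_2=e^{i\vartheta}$ with
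\[
c_0\le\frac{c_2\,t(u,J)}{4M}\le|\vartheta|\le\frac{4\,t(u,J)}{c_2}\le1 .
\]
Thus $|\zeta_1-\zeta_2|\ge c_0/2$, which contradicts \eqref{eq:zeta}.
\end{proof}

\section{Proof of Theorem~\ref{thm:dolg}}

We keep the notation of Section~\ref{sec:canc}.

\subsection{Contraction for functions dominated by $\rho$}

\begin{lemma}\label{lem:L1}
There is $\delta_2\in(0,1)$ such that, for large $|b|$ and all $\vp\in\BV$ with $|\vp|\le\rho$,
\[
\|\L_{h+ib}^n\vp\|_1\le C|b|^{-\delta_2}+\theta^n\Var\vp .
\]
\end{lemma}

\begin{proof}
Call a quantity \emph{small} if it is $O(|b|^{-c})$. The cells of level $k_0$ whose closures meet $X_n$ have total measure at most $CnM^{-\alpha k_0}$. This is small, and $|\L_{h+ib}^n\vp|\le\rho$, so we may ignore them. By \eqref{eq:mom}, the set
\[
W=\{y:r(f^jy)>\Theta-1\text{ for some }j<n\}
\]
has small $m$-measure.

Let $J_0$ be one of the remaining cells, and let $x_0\in J_0$. Put $\vp_w=\vp(y_w)/\rho(y_w)$ for tame leaves, and write $F$ and $Y$ for $F_u$ and $Y_u$ at the root. By Lemma~\ref{lem:dist}, a leaf that is not tame maps $J_0$ into $W$. For a tame leaf, replace $\vp(wx)$ by $\vp(y_w)$ and then $e^{-hr_w(x)}$ by $e^{-hr_w(x_0)}$. This gives, on $J_0$,
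\[
|\L_{h+ib}^n\vp-\rho(x_0)F|\le\L_h^n(\rho1_W)+\theta^n\Var\vp+C|b|^{-\delta_1}.
\]
Let $\nu_{J_0}$ be the normalized restriction of $\nu$ to $J_0$. Integrate the last inequality over $J_0$, average over $x_0$ with respect to $\nu_{J_0}$, and sum over the cells. By Cauchy--Schwarz and Lemma~\ref{lem:canc}, it remains to show that
\begin{equation}\label{eq:goal}
\int\E_{x_0}\int(1-\kappa)^{Y(w,x)}\,d\nu_{J_0}(x)\,dm(x_0)
\end{equation}
is small. Here $x_0$ ranges over the remaining cells, $J_0$ is the cell of $x_0$, and the leaf $w$ is chosen by the backward chain. The law of $y_w$ is at most $m$, and the law of $x$ is at most $\|\rho\|_\infty\nu$.

Fix $x_0$ and a tame leaf $w$. For $k_0\le k<K$, let $J_k$ be the cell of level $k$ containing $x$. Let $u_k$ be the first node on the path to $w$ with $t(u_k,J_k)\le c_2/4$. It does not depend on $x$. Its depth is at least $1$ because $|b|M^{-k}\ge1$, and at most $n-D$ by the choice of $A$. Moreover $t(u_k,J_k)\ge c_2/(4f'(y_{u_k}))$. Call $k$ \emph{available} if $y_{u_k}\in\G$. If $k$ is available and $J_k$ splits, then $(u_k,J_k)$ is active. Let $N_*$ be the number of such $k$.

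At each such level, given $J_k$, the point $x$ falls in the marked child with probability at least $c_1$. Conditioning successively on the cells $J_k$ gives
\begin{equation}\label{eq:mart}
\int(1-\kappa)^{Y(w,x)}(1-c_1\kappa)^{-N_*}\,d\nu_{J_0}(x)\le1 .
\end{equation}

A node $u$ equals $u_k$ for at most $1+\log^+f'(y_u)/\log M\le C_2r(y_u)$ values of $k$. So the number of unavailable levels is at most $C_2\sum_{j<n}(r1_{I\setminus\G})(f^jy_w)$. By Lemma~\ref{lem:LD}, this is at most $C_2\eps n\le\alpha K/12$ outside an event of small probability. Together with Lemma~\ref{lem:split}, this shows that outside an event of small probability the leaf $w$ is tame and
\[
N_*\ge\alpha K/4-k_0-\alpha K/12\ge\alpha K/12 .
\]
By \eqref{eq:mart}, the rest of \eqref{eq:goal} is at most $(1-c_1\kappa)^{\alpha K/12}$, which is small.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:dolg}]
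First let $s=h+ib$ and $\|\vp\|_b\le1$. Put $\vp_j=\L_s^{jn}\vp$, and recall that $\theta^n\le|b|^{-3}$. We use $|\L_s^n\vp|\le\L_h^n|\vp|$ together with \eqref{eq:LY1} and \eqref{eq:LY2}. Since $\L_h1\le C\rho$, we get $|\vp_1|\le C\rho$ and $\Var\vp_1\le C|b|^2$. Lemma~\ref{lem:L1} then gives $\|\vp_2\|_1\le C|b|^{-\delta_2}$, while $\Var\vp_2\le C|b|$. Next, $\|\vp_3\|_\infty\le C|b|^{-\delta_2}$ and $\Var\vp_3\le C|b|$. One more application of \eqref{eq:LY2} shows that
\[
\|\L_{h+ib}^l\|_b\le C|b|^{-\delta_2}\qquad\text{for all }l\ge4n .
\]

Fix $l=5n$, and consider the disc of radius $\min\{1,h/2\}$ about $h+ib$. The function $s\mapsto\log\|\L_s^l\|_b$ is subharmonic. It is at most $C\log|b|$ on the disc, by \eqref{eq:LY3}, and at most $C-\delta_2\log|b|$ on the vertical diameter. In either half-disc, the semicircle has harmonic measure $O(|\sigma-h|)$ as seen from $\sigma+ib$. So there is $\eps_0>0$ such that $\|\L_{\sigma+ib}^l\|_b\le|b|^{-\delta_2/2}$ for $|\sigma-h|\le\eps_0$ and large $|b|$.

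An arbitrary iterate is a power of $\L_s^l$ times an iterate of order less than $l$. The latter has norm at most $|b|^C$ by \eqref{eq:LY3}, and the theorem follows.
\end{proof}

\begin{cor}\label{cor:res}
There are $\delta_3\in(0,\frac12)$ and an integer $k_1$ such that $(1-\L_s)^{-1}$ is analytic on $|\sigma-h|\le\delta_3$, except for a simple pole at $h$ with residue $\vp\mapsto\rho\,\nu(\vp)/\bar r$. In this strip its norm on $\BV$ is $O(|b|^{k_1})$ for $|b|\ge1$.
\end{cor}

\begin{proof}
For large $|b|$, sum the Neumann series using Theorem~\ref{thm:dolg} and \eqref{eq:LY3}. Near $s=h$, the simple eigenvalue has derivative $-\nu(\L_h(r\rho))=-\bar r$, which gives the pole. By compactness and the bound on the essential spectral radius, it remains to exclude a non-zero $\vp\in\BV$ with $\L_{h+ib}\vp=\vp$ and $b\ne0$.

Such a function satisfies $|\vp|\le\L_h^n|\vp|$, so $\|\vp\|_1>0$ by \eqref{eq:LY1}. Both sides have the same integral, so equality holds almost everywhere. By ergodicity, $|\vp|$ is almost everywhere a multiple of $\rho$. Equality in the triangle inequality shows that $\chi=\vp/|\vp|$ satisfies $e^{-ibr}\chi=\chi\circ f$ almost everywhere. Hence $\chi^k\rho$ is fixed by $\L_{h+ikb}$ in $L^1(\nu)$ for every $k$. But this operator has norm at most $1$ on $L^1(\nu)$, and for large $k$ its powers tend to zero on the dense subspace $\BV$. This is a contradiction.
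\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

We count preimages first and then compare them with periodic points, as Lalley \cite{La} does in the Markov case.

\subsection{Counting preimages}

\begin{lemma}\label{lem:ren}
Let $\Xi:\R\to\BV$ be of class $C^{k_1+2}$ with support in $[-\tau,\tau]$. Uniformly in $x\in I$ and $t\ge0$,
\[
\sum_{n\ge0}\sum_{f^ny=x}e^{-hr_n(y)}\,\Xi(r_n(y)-t)(y)=\frac{\rho(x)}{\bar r}\int\nu(\Xi(u))\,du+O\big(e^{\tau-\delta_3t}\|\Xi\|_{C^{k_1+2}}\big).
\]
For an interval $J$, let $N_J(x,T)$ be the number of pairs $(n,y)$ with $y\in J$, $f^ny=x$ and $r_n(y)\le T$. There is $\delta_4>0$ such that, uniformly in $J$ and $x$,
\begin{equation}\label{eq:pre}
N_J(x,T)=\frac{\rho(x)\nu(J)}{h\bar r}\,e^{hT}+O(e^{(h-\delta_4)T}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat\Xi(z)=\int e^{zu}\Xi(u)\,du$. By Fourier inversion, the sum equals
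\[
\frac1{2\pi i}\int_{\operatorname{Re}z=\delta_3}e^{zt}\big((1-\L_{h+z})^{-1}\hat\Xi(z)\big)(x)\,dz .
\]
Integration by parts gives $\Var\hat\Xi(z)\le Ce^\tau|z|^{-k_1-2}\|\Xi\|_{C^{k_1+2}}$ for $|\operatorname{Re}z|\le\delta_3$. Move the contour to $\operatorname{Re}z=-\delta_3$ using Corollary~\ref{cor:res}.

For \eqref{eq:pre}, take $t=T$ and $\Xi(u)=e^{hu}\chi(u)1_J$. Here $\chi$ is a smooth upper or lower approximation of $1_{[-\tau/2,0]}$, with transitions of width $e^{-\tau}$. Since $\L_h^n1\le C$, there are at most $CTe^{h(T-\tau/2)}$ pairs with $r_n(y)\le T-\tau/2$. The total error is $e^{hT}O(e^{C\tau-\delta_3T}+e^{-\tau}+Te^{-h\tau/2})$. Let $\tau$ be a small multiple of $T$.
\end{proof}

\subsection{From preimages to periodic points}

Let $\Pi_J(T)$ be the number of pairs $(n,x)$ with $n\ge1$, $x\in J$, $f^nx=x$ and $r_n(x)\le T$. Only $n\le n_T:=\lceil T/\inf r\rceil$ occur. By expansion, each inverse branch has at most one fixed point.

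Call $w\in\H_n$ \emph{short} if $2^n\le e^{hT/2}$, and \emph{long} otherwise. There are $O(e^{hT/2})$ short branches, and $\theta^n\le e^{-c_3T}$ for long ones, with $c_3>0$ fixed. Applying \eqref{eq:LY1} to $1_J$ gives, for every interval $J$,
\begin{equation}\label{eq:upper}
\Pi_J(T)\le Ce^{hT}\big(T\nu(J)+e^{-cT}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\|\Phi\|_{\rm Lip}\le1$. We now put $\Theta=\eps_1T$, with $\eps_1>0$ to be chosen, and define
\[
a(x)=\int_0^{r(x)}\Phi(Z_{\Theta+u}(x,0))\,du .
\]
Then $|a|\le r$. Since leaves are contracted, the sum of $a$ over the periodic orbit of $f$ corresponding to $\gamma$ is $\int_\gamma\Phi\,dt+O(\ell(\gamma)e^{-\lambda\Theta})$. Likewise $\int a\,dm=\bar r\mu(\Phi)+O(e^{-\lambda\Theta})$.

Call an error \emph{negligible} if it is $O\big(T^C(e^{hT-c\Theta}+e^{(h-c)T+C\Theta})\big)$, with exponents $c$ and $C$ independent of $\eps_1$. By \eqref{eq:upper}, the repetitions of orbits of period at most $T/2$ are negligible. Hence \eqref{eq:equi} follows, by taking $\eps_1$ small, once we show that
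\begin{equation}\label{eq:target}
\sum_{n\ge1}\ \sum_{f^nx=x,\ r_n(x)\le T}a(x)=\frac{e^{hT}}{h\bar r}\int a\,dm
\end{equation}
up to a negligible error.

Partition $[-1,1)$ into half-open intervals $Q$ of equal length $\eta\asymp e^{-C_4\Theta}$, with midpoints $x_Q$. Call $Q$ \emph{regular} if its closure misses $X_{n_T}\cup\{0\}$ and $r\le\Theta$ on $Q$. Take $C_4$ so large that the bound in Lemma~\ref{lem:dist} for $|J|=\eta$ is at most $e^{-\Theta}$. By Gronwall's inequality and \eqref{eq:poly}, we can also arrange that $a$ varies by at most $e^{-\Theta}$ on each regular $Q$.

For large $T$, the set $\{r>\Theta\}\cup\{0\}$ is an interval of $\nu$-measure at most $2e^{-h\Theta}$. So the irregular $Q$ form $O(T)$ intervals of total measure $O(T\eta^\alpha+e^{-h\Theta})$. They contribute negligibly to both sides of \eqref{eq:target}, by \eqref{eq:upper} and because $r\in L^2(m)$.

Call $w\in\H_n$ \emph{wild} if some $y\in\range(w)$ has $r_n(y)\le T$ and $r(f^jy)>\Theta$ for some $j<n$. For such $y$,
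\[
1\le e^{hT-h\Theta}\,e^{-hr_j(y)}\,e^{-hr_{n-j-1}(f^{j+1}y)} .
\]
Apply \eqref{eq:LY1} with $\vp=1$ to each of the last two factors, and sum over $j$ and $n$. This shows that there are at most $CT^2e^{hT-h\Theta}$ wild branches.

Now let $Q$ be regular, and let $w\in\H_n$ be long, with $n\le n_T$. If $w$ is defined at one point of $Q$, it is defined on the closure of $Q$. It is an increasing contraction there, and $|w(Q)|<e^{-c_3T}$ for large $T$. Let $Q^-$ be $Q$ with a piece of length $e^{-c_3T}$ removed at each end. Then:
\begin{itemize}
\item If $w$ has a fixed point in $Q$, then $w(x_Q)$ lies between this point and $x_Q$, so $w(x_Q)\in Q$.
\item If $w(x_Q)\in Q^-$, then $w$ maps the closure of $Q$ into $Q$, so it has a fixed point in $Q$.
\item Suppose that $w$ is not wild and has a fixed point $x\in Q$. If one of $r_w(x)$ and $r_w(x_Q)$ is at most $T$, then they differ by at most $e^{-\Theta}$, by Lemma~\ref{lem:dist}.
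\end{itemize}
Therefore
\[
N_{Q^-}(x_Q,T-e^{-\Theta})-e_Q\le\Pi_Q(T)\le N_Q(x_Q,T+e^{-\Theta})+e_Q,
\]
where $e_Q$ counts all short branches and those wild branches which have a fixed point in $Q$. Each wild branch is counted for at most one $Q$, so $\sum_Qe_Q$ is negligible. Also $\nu(Q\setminus Q^-)\le Ce^{-\alpha c_3T}$. By \eqref{eq:pre}, the sum
\[
\sum_{Q\text{ regular}}\Big|\Pi_Q(T)-\frac{\rho(x_Q)\nu(Q)}{h\bar r}e^{hT}\Big|
\]
is negligible. Finally, $\sum_Qa(x_Q)\rho(x_Q)\nu(Q)$ differs from the integral of $a$ over the regular intervals, with respect to $m$, by $O(e^{-\Theta}+\Theta\eta^\alpha\Var\rho)$. This proves \eqref{eq:target}, and hence \eqref{eq:equi}.

For $\Phi=1$ we obtain $\sum_{\ell(\gamma)\le T}\ell(\gamma)=e^{hT}/h+O(e^{(h-\delta)T})$. Partial summation gives the formula for $\pi(T)$.
\end{proof}

\appendix

\section{Proofs of Propositions~\ref{prop:spec} and \ref{prop:LY}}\label{app:LY}

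The arguments are those of Hofbauer \& Keller \cite{HK} and Rychlik \cite{R}. We construct a number $h$ with the stated properties, and identify it with the entropy at the end. Uniqueness of the measure of maximal entropy for Lorenz attractors is not new; see \cite{PYY}.

\smallskip\noindent
{\bf Variation.} Put $G_n=e^{-sr_n}$ and $\theta_0=e^{-\sigma\inf r}$. Since $G_n$ vanishes at the cut points,
\begin{equation}\label{eq:A1}
\sum_{w\in\H_n}\Var\L_s^n(1_{\range(w)}\vp)=\Var(G_n\vp)\le\theta_0^n\Var\vp+\int_I|\vp|\,|G_n'|\,dx .
\end{equation}
The left-hand side bounds both $\Var\L_s^n\vp$ and $\sum_w\sup_{\range(w)}|G_n\vp|$. As $r$ is monotone on each side near $0$, we have $\int|G_1'|\,dx\le C|s|$ for $\sigma$ bounded away from $0$, and $s\mapsto G_1\in\BV$ is analytic. The product rule and a change of variables give
\begin{equation}\label{eq:A2}
\int_I|G_n'|\,dx\le\sum_{j<n}\theta_0^{n-j-1}\int_I(\L_\sigma^j1)\,|G_1'|\,dx .
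\end{equation}
With $\L_\sigma^j1\le2^j$, this proves \eqref{eq:LY3}.

Divide $I$ into finitely many intervals $J$ with $\int_J|G_n'|\,dx\le\theta_0^n$. Then \eqref{eq:A1} gives
\begin{equation}\label{eq:A3}
\Var(G_n\vp)\le2\theta_0^n\Var\vp+\sum_J\inf_J|\vp| .
\end{equation}
So $\L_s^n$ has norm at most $2\theta_0^n$ on a closed subspace of finite codimension. Hence the essential spectral radius of $\L_s$ is at most $\theta_0$.

\smallskip\noindent
{\bf The measure $\nu$.} The function $p(\sigma)=\lim\frac1n\log\|\L_\sigma^n1\|_\infty$ is convex on $(0,\infty)$, and $p(\sigma)\le\log2-\sigma\inf r$. Since $\int\L_\sigma^n1\,dx=\int e^{-\sigma r_n}(f^n)'\,dx$, hypothesis (L3) gives $p(\sigma)>0$ for $\sigma<\lambda$. Thus $p$ is finite and continuous, and has a zero $h>0$.

The spectral radius of $\L_h$ on $\BV$ is at least $1$, and all eigenvalues have modulus at most $1$. So there is an eigenfunction $\vp$ whose eigenvalue has modulus $1$. For $t>1$, positivity gives $(t-\L_h)^{-1}|\vp|\ge|\vp|/(t-1)$. Hence $1$ is a pole of the resolvent. Its leading Laurent coefficient is a non-zero positive operator. Evaluating it at a suitable point and normalizing gives a positive functional $\nu$ with $\nu(1)=1$ and $\nu\circ\L_h=\nu$.

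This functional gives mass at most $\theta_0^n$ to each point and to each $\range(w)$, $w\in\H_n$. Step functions are uniformly dense in $\BV$, so $\nu$ is a non-atomic probability measure. If an open interval $J$ had measure zero, so would every $f^n(J)$, because $\L_h^n1_J>0$ there. By (L4), $\nu$ has full support.

Now \eqref{eq:A3} gives $\Var(e^{-hr_l}\vp)\le\frac12\Var\vp+C\|\vp\|_1$ for a fixed large $l$. Apply this to each $\L_h^n(1_{\range(w)}\vp)$ and sum over $w\in\H_n$. By the identity in \eqref{eq:A1},
\[
\Var(e^{-hr_{n+l}}\vp)\le\tfrac12\Var(e^{-hr_n}\vp)+C\|\vp\|_1 .
\]
Iteration proves \eqref{eq:LY1}. In particular $\L_h^j1\le C$, so \eqref{eq:A1} and \eqref{eq:A2} give \eqref{eq:LY2}.

\smallskip\noindent
{\bf The eigenfunction.} The powers of $\L_h$ are bounded. Hence the eigenvalue $1$ is semisimple, and the Ces\`aro means converge to its projection. The operator $\L_h$ preserves the continuous functions vanishing at $\pm1$. So there is such a function $\rho\ge0$ with $\L_h\rho=\rho$ and $\nu(\rho)=1$. It is positive on $(-1,1)$ by (L4). Points near $\pm1$ have preimages only near $0$, where $\rho$ is bounded below. This gives $\L_h1\le C\rho$.

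Suppose that $\vp$ is real, $\L_h\vp=\vp$ and $\nu(\vp)=0$. Its positive and negative parts are fixed by $\L_h$ almost everywhere. If $\|\vp\|_1>0$, each part is positive on an interval, hence almost everywhere by (L4), which is absurd. So $\|\vp\|_1=0$, and $\vp=0$ by \eqref{eq:LY1}. Thus the eigenvalue is simple. As $\BV$ is dense in $L^1(\nu)$, the measure $m$ is ergodic. Also $\int e^{hr}d\nu\le2$, so $\bar r<\infty$.

\smallskip\noindent
{\bf Entropy.} Let $\tilde m$ be an ergodic $f$-invariant probability with $\int r\,d\tilde m<\infty$. It gives no mass to $\pm1$, since these points have no preimages. Put $P=e^{-hr}\rho/\rho\circ f\le1$. The coboundary $\log\rho-\log\rho\circ f$ is bounded above by $hr$, so its integral is zero. Hence $-\int\log P\,d\tilde m=h\int r\,d\tilde m$.

The partition into two branches is generating. By Rokhlin's formula, the entropy of $\tilde m$ is $-\int\log\tilde P\,d\tilde m$, where $\tilde P$ gives the conditional probabilities of the preimages under $\tilde m$. By Jensen's inequality, this entropy is at most $h\int r\,d\tilde m$, with equality exactly when $\tilde P=P$ almost everywhere. Equality holds for $m$. Conversely, it implies that $\tilde m(\vp)=\tilde m(\rho^{-1}\L_h^n(\rho\vp))$ for all $n$ and $\vp\in\BV$. Taking Ces\`aro means gives $\tilde m=m$.

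The return map is injective and contracts leaves. So the ergodic measures of the flow on $\Lambda$, other than the point mass at $O$, correspond bijectively to the measures $\tilde m$. By Abramov's formula, the entropy is divided by $\int r\,d\tilde m$. The variational principle now shows that $h$ is the topological entropy, and that $\mu$ alone attains it.\qed

\section{Proof of Theorem~\ref{thm:mix}}\label{app:mix}

Let $\Phi$ and $\Psi$ have Lipschitz norm at most $1$, let $t$ be large, and let $\tau$ be a small multiple of $t$. Put
\[
\Phi_\tau(u)(x)=\Phi(Z_{\tau+u}(x,0))\,1_{\{0\le u<r(x)\}},
\]
and define $\Psi_\tau$ in the same way. By invariance of $\mu$ and contraction of leaves,
\[
\int\Phi\cdot\Psi\circ Z_t\,d\mu=\frac1{\bar r}\iint\Phi_\tau(u)(y)\sum_{n\ge0}\Psi_\tau(u+t-r_n(y))(f^ny)\,du\,dm(y)+O(e^{-\lambda\tau}).
\]
The sum has at most one non-zero term.

Multiply $\Phi_\tau$ by $1_{\{r\le\tau\}}$, and convolve in $u$ with a smooth bump of width $e^{-\tau}$. Call the result $\tilde\Phi$. By \eqref{eq:mom}, it differs from $\Phi_\tau$ by $O(e^{-c\tau})$ in $L^1(du\,dm)$. By Gronwall's inequality and \eqref{eq:poly}, the function $\Xi=\rho\tilde\Phi$ satisfies $\|\Xi\|_{C^{k_1+2}}\le Ce^{C\tau}$. After a change of variables, the correlation integral equals
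\[
\frac1{\bar r}\iint\Psi_\tau(u)(x)\Big[\sum_{n\ge0}\sum_{f^ny=x}e^{-hr_n(y)}\,\Xi\big(r_n(y)-(t-u)\big)(y)\Big]du\,d\nu(x)+O(e^{-c\tau}).
\]
For $u\le t/2$, Lemma~\ref{lem:ren} shows that the bracket is $\rho(x)\mu(\Phi)+O(e^{-c\tau}+e^{C\tau-\delta_3t/2})$. For $u>t/2$ it is $O(t)$, and the region $t/2<u<r(x)$ has measure $O(e^{-ht/2})$ by \eqref{eq:mom}. Finally, $\bar r^{-1}\iint\Psi_\tau\,du\,dm=\mu(\Psi)+O(e^{-\lambda\tau})$. If $\tau/t$ is small enough, all these errors are exponentially small in $t$.\qed

\end{document}
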